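# Non-simple rings of differential operators on reductive quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a complex reductive group $H$ act linearly on a vector space $V$. Levasseur and Stafford asked whether the ring of differential operators on $\mathbb C[V]^H$ is always simple. This holds for finite groups and tori, and Smith and Van den Bergh proved an analogue in positive characteristic. We show that the answer is no. There is a counterexample with $H=SL_2\times\mathbb G_m$ and $\dim V=10$, and there is one for every connected reductive group that is neither a torus nor semisimple. The first comes from a necessary and sufficient criterion for simplicity on cones over flag varieties. The criterion is stated in terms of a set of walls, which we compute for all full flag varieties and for all partial flag varieties of type A.

## 1. Introduction

### 1.1. Differential operators on rings of invariants

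For a commutative $\mathbb C$-algebra $R$, let $D(R)$ be Grothendieck's ring of differential operators. Levasseur and Stafford [LS1] proved that $D(R)$ is simple for the classical rings of invariants, and asked:

> If a reductive group $H$ acts linearly on $V$, is $D(\mathbb C[V]^H)$ a simple ring?

The answer is yes for finite groups [Le], for tori [V1], and for a class of representations of $SL_2$ [V2]. Smith and Van den Bergh [SV] proved simplicity for every graded direct summand of a polynomial ring over a perfect field of positive characteristic. They left the question open in characteristic zero, and we know of no earlier counterexample.

### 1.2. Differential operators on the base affine space

Let $G$ be semisimple with maximal unipotent subgroup $U$. The ring $D(G/U)$ is simple [LS2], building on [BBP]. Its isotypic components are lattices of intertwiners between universal Verma modules [GR]. Macerato, Wei and Yu [MWY] compare two descriptions of these lattices. At $\hbar=1$, up to a constant, the two differ in weight $\nu$ by the *$\Gamma$-gauge*

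$$\frac{\Gamma_G(y)}{\Gamma_G(y+\nu)},\qquad \Gamma_G(y)=\prod_{\alpha>0}\Gamma\bigl(1+\langle y,\check\alpha\rangle\bigr).\tag{1.1}$$

Their method combines two coordinates on each lattice, multiplicativity under composition, an analysis wall by wall, and a Hartogs argument in codimension two. All positive roots contribute to (1.1), and the counterexamples below were found from the walls of the non-simple ones.

### 1.3. Cones over flag varieties

Let $G$ be simply connected and $P\ne G$ a parabolic subgroup. Put $\Lambda=\operatorname{Pic}(G/P)$ and $\mathfrak a^*=\Lambda\otimes\mathbb C$, and let $2\rho_P\in\Lambda$ be the anticanonical class. For dominant $\nu$ put $V_\nu=H^0(G/P,\mathcal O(\nu))$. For ample $\mu$ put

$$R_\mu=\bigoplus_{k\ge0}V_{k\mu}.$$

Levasseur and Stafford [LS2] studied $R_\mu$ as a module over $D(R_\mu)$. Quadric cones were treated in [LSS]. See also Hsu's recent work [Hs] on Weyl algebras of Braverman–Kazhdan spaces.

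Choose highest weight vectors $f_\nu\in V_\nu$ with $f_\nu f_{\nu'}=f_{\nu+\nu'}$. In §3 we construct a minimal operator $\partial_\nu$ on $G/[P,P]$ and a polynomial $b_\nu$ on $\mathfrak a^*$ with

$$\partial_\nu f_\lambda=b_\nu(\lambda+\rho_P)\,f_{\lambda-\nu}.$$

Polynomials of this kind were studied by Kashiwara [Ka] and Gyoja [Gy]. Put

$$\Sigma=\bigcup_{\nu\text{ dominant}}\{y\in\mathfrak a^*\mid b_\nu(y)=0\}.$$

### 1.4. Main result

**Theorem 1.1.** *The question of Levasseur and Stafford has a negative answer.*

*(a) Let $H=SL_2\times\mathbb G_m$ act on $V=\operatorname{Mat}_{2\times4}\oplus\mathbb C^2$ by $(g,t)(x,z)=(tgx,t^{-1}z)$. Then $D(\mathbb C[V]^H)$ is not simple.*

*(b) Every connected reductive group $H$ that is neither a torus nor semisimple has a representation $V$ for which $D(\mathbb C[V]^H)$ is not simple.*

Part (a) is a special case of the following criterion.

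**Theorem 1.2.** *The ring $D(R_\mu)$ is simple if and only if the line $\rho_P+\mathbb C\mu$ does not meet $\Sigma\cap(-\Sigma)$. The set $\Sigma$ is a union of hyperplanes, and:*

*(i) no point of $\Sigma$ has antidominant real part;*

*(ii) if $P$ is a Borel subgroup, then*
$$\Sigma=\bigcup_{\alpha>0}\{y\mid\langle y,\check\alpha\rangle\in\mathbb Z_{>0}\};$$

*(iii) if $G$ is a product of special linear groups, and $y$ has the value $y_i$ on a block of size $n_i$ of the Levi subgroup, then*
$$\Sigma=\bigcup_{i<j}\Bigl\{y\ \Big|\ y_i-y_j\in\tfrac{|n_i-n_j|}2+\mathbb Z_{>0}\Bigr\},$$
*where $i,j$ run over blocks in the same simple factor.*

**Corollary 1.3.** *(a) If $\mu$ is proportional to $\rho_P$, that is, if $R_\mu$ is $\mathbb Q$-Gorenstein, then $D(R_\mu)$ is simple. This covers every maximal parabolic subgroup.*

*(b) Let $G/P=\operatorname{Gr}(k,n)\times\mathbb P^{m-1}$ with $2k\le n$ and $m\ge2$, and let $\mu=(a,b)$. Then $D(R_\mu)$ fails to be simple if and only if $ib/a$ is an integer $\ge m$ for some $i\in\{1,\dots,k-1\}$.*

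**Remark 1.4 (What is not proved).** Theorem 1.1 leaves the question open for semisimple $H$. Such quotients are Gorenstein, and by Corollary 1.3(a) no Gorenstein cone over a flag variety is a counterexample. The criterion in Theorem 1.2 holds for all $P$, but we give a closed formula for $\Sigma$ only in cases (ii) and (iii).

### 1.5. Strategy of the proof

A proper non-zero ideal of $D(R_\mu)$ leads to a module with only finitely many degrees. The set $\Sigma$ records the parameters at which a module can stop in the downward direction, and $-\Sigma$ those at which it can stop in the upward direction. The analysis follows the method of [MWY], though we use no theorem from that paper.

1. We study lattices of lowering operators over all of $\mathfrak a^*$. Each has rank one and carries two coordinates $b^\pm$, which play the roles of the top component and the coinvariant class in [MWY].
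2. The generators of these lattices are multiplicative, so $(b_\nu)$ is a cocycle. Comparing the two coordinates wall by wall gives (ii) and (iii).
3. The line $\rho_P+\mathbb C\mu$ may pass through the intersection of two walls, where a generator could vanish and cancel the zeros we need. A Hartogs argument shows that this never happens.

Two other ingredients are borrowed. Lemma 3.2 is the central character argument of Beilinson and Bernstein [BB], and the sign estimate in Corollary 3.4 is the one behind Vogan's weakly fair range [Vo]. Testing simplicity by two-sided functional equations is in the spirit of Jeffries and Lieberman [JL].

**Organization.** §2 fixes notation. §3 constructs $\partial_\nu$ and $b_\nu$, §4 computes $\Sigma$, and §5 proves the Hartogs property. §6 proves Theorem 1.2, Corollary 1.3 and Theorem 1.1(a). §7 proves Theorem 1.1(b) and can be read on its own. Appendix A checks Theorem 1.1(a) directly.

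### 1.6. Conventions

- We work over $\mathbb C$. For a smooth variety $X$, we write $D(X)$ for the global sections of $\mathscr D_X$.
- If $R$ is a finitely generated domain and $X\subset\operatorname{Spec}R$ is smooth and open with $\mathcal O(X)=R$, then $D(R)=D(X)$.
- The symbol $\doteq$ means equality up to a non-zero constant.
- Dominant and antidominant are meant in the weak sense.

## 2. Preliminaries

### 2.1. Notation

Fix a maximal torus $T\subset G$ and a set of positive roots. We take $P$ to contain the Borel subgroup with the *negative* roots, so that $V_\nu$ has highest weight $\nu$. Let $L\supset T$ be the Levi subgroup of $P$, with roots $\Phi_L$. Let $W$ be the Weyl group of $G$ and $(\,,)$ the Killing form.

The lattice $\Lambda$ is the character lattice of $A=P/[P,P]$, and $\mathfrak a^*\subset\mathfrak t^*$ is the orthogonal complement of $\Phi_L$. Let $\Lambda^+\subset\Lambda$ be the set of dominant elements. We have $\rho=\rho_L+\rho_P$.

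Put $Y=G/P$ and $X=G/[P,P]$. The variety $X$ is quasi-affine, and $\pi\colon X\to Y$ is an $A$-torsor. A local function on $X$ has *degree* $\lambda$ if it is a section of $\mathcal O(\lambda)$. Thus $\mathcal O(X)=\bigoplus_{\nu\in\Lambda^+}V_\nu$, and the product $V_\nu\otimes V_{\nu'}\to V_{\nu+\nu'}$ is the Cartan projection.

Put $\mathcal D=D(X)=\bigoplus_{\nu\in\Lambda}\mathcal D_\nu$, where $\mathcal D_\nu$ raises degrees by $\nu$. The action of $A$ gives an embedding $\mathsf S=\mathbb C[\mathfrak a^*]\subset\mathcal D_0$. We normalize it so that $p\in\mathsf S$ acts in degree $\lambda$ by $p(\lambda+\rho_P)$, and we write $y$ for the variable. Then $p(y)\,d=d\,p(y+\nu)$ for $d\in\mathcal D_\nu$.

### 2.2. Zero loci of operators

Let $\Omega\subset Y$ be a non-empty affine open set over which $\pi$ is trivial. Then

$$D(\pi^{-1}\Omega)_\nu=D(\Omega)\otimes t^\nu\,\mathsf S .$$

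Evaluating the right coefficients of $d\in\mathcal D_\nu$ at a point $y$ gives $d(y)\in D(\Omega)$. The closed set

$$Z(d)=\{y\in\mathfrak a^*\mid d(y)=0\}$$

does not depend on the trivialization. It does not depend on $\Omega$ either, because restriction of differential operators to a smaller open set is injective.

**Lemma 2.1.** *Let $d\in\mathcal D_\nu$ and let $d'\in\mathcal D$ be homogeneous.*

*(a) $Z(d'd)=Z(d)\cup(Z(d')-\nu)$.*

*(b) If $p\in\mathsf S$ is irreducible and $\{p=0\}\subset Z(d)$, then $d\in\mathcal D_\nu\,p$.*

*Proof.* We have $(d'd)(y)=d'(y+\nu)\,d(y)$, and $D(\Omega)$ is a domain. This gives (a). In (b), the operator $d$ is uniquely divisible by $p$ over each $\Omega$, and the quotients glue. ∎

### 2.3. The cone

Fix an ample $\mu$. Put $R=R_\mu$ and $\mathfrak m=R_{>0}$. The ring $R$ is generated in degree one, and it is the ring of functions on the smooth punctured cone $X/\ker\mu$. Put

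$$\mathcal B=D(R)=\bigoplus_{k\in\mathbb Z}\mathcal B_k,$$

and let $E\in\mathcal B_0$ be the Euler operator.

Locally on $Y$, the space $\mathcal B_k$ is modelled on $D(\Omega)\otimes t^{k\mu}\mathbb C[E]$. Restriction to functions of degree in $\mathbb Z\mu$ gives $G$-equivariant maps $\mathcal D_{k\mu}\to\mathcal B_k$ that respect products. In the local models they are the substitution $y=\rho_P+E\mu$.

The actions of $G$ on $\mathcal D$ and $\mathcal B$ are rational, and $\mathfrak g$ acts by commutators with vector fields. Hence every two-sided ideal of $\mathcal B$ is graded and $G$-stable.

**Lemma 2.2.** *$\mathcal D_0^G=\mathsf S$ and $\mathcal B_0^G=\mathbb C[E]$.*

*Proof.* The principal symbol of an element of $\mathcal D_0^G$ is a $P$-invariant polynomial on $[\mathfrak p,\mathfrak p]^\perp\subset\mathfrak g^*$. This space maps onto $\mathfrak a^*$ with kernel $\mathfrak p^\perp$, and a central cocharacter of $L$ contracts that kernel. So the symbol is a polynomial on $\mathfrak a^*$, and we conclude by induction on the order. For $\mathcal B$, replace $\mathfrak a^*$ by the line $\mathbb C\mu$. ∎

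## 3. The lattices of lowering operators

### 3.1. Two coordinates

For $\nu\in\Lambda^+$, let $\mathcal L_\nu\subset\mathcal D_{-\nu}$ be the right $\mathsf S$-module of lowest weight vectors of weight $-\nu$ for $G$. An element $d\in\mathcal L_\nu$ extends uniquely to a $G$-map $V_\nu^*\to\mathcal D_{-\nu}$ that sends the lowest weight vector dual to $f_\nu$ to $d$.

Let $(g_i)$ be a basis of $V_\nu$, and let $d_i$ be the images of the dual basis. By Lemma 2.2, the operators

$$b^-(d)=\sum_i g_i\,d_i,\qquad b^+(d)=\sum_i d_i\,g_i$$

lie in $\mathsf S$.

**Lemma 3.1.** *The $\mathsf S$-linear map $b^-\colon\mathcal L_\nu\to\mathsf S$ is injective. If $\lambda-\nu\in\Lambda^+$, then*

$$d\,f_\lambda=b^-(d)(\lambda+\rho_P)\,f_{\lambda-\nu}.$$

*The same holds for the $\mathbb C[E]$-module of lowest weight vectors of weight $-k\mu$ in $\mathcal B_{-k}$.*

*Proof.* The map $\phi\mapsto\sum g_i\otimes d_i\phi$ is a $G$-map $V_\lambda\to V_\nu\otimes V_{\lambda-\nu}$. It therefore sends $f_\lambda$ to $c\,f_\nu\otimes f_{\lambda-\nu}$ for a scalar $c$. Multiplying the two factors shows that $c=b^-(d)(\lambda+\rho_P)$.

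If $b^-(d)=0$, these maps vanish. The operator $d$ also kills $V_\lambda$ when $\lambda-\nu\notin\Lambda^+$, since there are no functions of degree $\lambda-\nu$. So $d$ kills $\mathcal O(X)$, and $d=0$. The proof for $\mathcal B$ is identical. ∎

### 3.2. Existence

As a $P$-module, $V_\nu$ has the quotient $\mathbb C_\nu$. Its other composition factors are irreducible $L$-modules with highest weights $\nu-\beta_1,\dots,\nu-\beta_r$. Each $\beta=\beta_j$ has three properties:

$$\beta\text{ is a sum of positive roots},\qquad \beta\notin\operatorname{span}\Phi_L,\qquad -\beta\text{ is }L\text{-dominant}.\tag{3.1}$$

Let $\chi_\eta$ be the character by which the center $Z(\mathfrak g)$ of $U(\mathfrak g)$ acts on modules of highest weight $\eta-\rho$.

**Lemma 3.2.** *For every $z\in Z(\mathfrak g)$ there is $d\in\mathcal L_\nu$ with*

$$b^-(d)=\prod_{j=1}^r\bigl(\chi_{y+\rho_L}(z)-\chi_{y+\rho_L-\beta_j}(z)\bigr).\tag{3.2}$$

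*In particular $\mathcal L_\nu\neq0$.*

*Proof.* Multiplication $\operatorname{mult}\colon V_\nu\otimes\mathcal O_X\to\mathcal O_X$ is a surjection of vector bundles. Let $\mathfrak g$ act diagonally on its source, and let $\mathsf S$ act there through the total degree.

In total degree $\lambda$, the kernel of $\operatorname{mult}$ is filtered by the homogeneous bundles on $Y$ attached to the $L$-modules of highest weights $\lambda-\beta_j$. The element $z$ acts on local sections of the $j$-th bundle by $\chi_{\lambda-\beta_j+\rho}(z)$. Hence the differential operator

$$\Theta=\prod_j\bigl(z-\chi_{y+\rho_L-\beta_j}(z)\bigr)$$

annihilates the kernel.

Since $\operatorname{mult}$ has local $\mathcal O_X$-linear sections, we get $\Theta=\delta\circ\operatorname{mult}$ for a unique differential operator $\delta\colon\mathcal O_X\to V_\nu\otimes\mathcal O_X$. It is $G$-equivariant and preserves total degree, so it has the form $\sum g_i\otimes d_i$ for some $d\in\mathcal L_\nu$. Now $b^-(d)=\operatorname{mult}\circ\,\delta$, and $z$ acts on $\mathcal O_X$ by $\chi_{y+\rho_L}(z)$. This gives (3.2).

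For the Casimir element, the $j$-th factor is

$$2(y,\beta_j)+2(\rho_L,\beta_j)-(\beta_j,\beta_j).\tag{3.3}$$

It is non-constant on $\mathfrak a^*$ by (3.1), so $d\ne0$. ∎

### 3.3. Multiplicativity

**Proposition 3.3.** *The module $\mathcal L_\nu$ is free of rank one. An element $d$ generates it if and only if $Z(d)$ contains no hypersurface. If $\partial_\nu$ is a generator and $b_\nu=b^-(\partial_\nu)$, then*

$$\partial_{\nu+\nu'}\doteq\partial_{\nu'}\partial_\nu,\qquad b_{\nu+\nu'}(y)\doteq b_\nu(y)\,b_{\nu'}(y-\nu).\tag{3.4}$$

*Proof.* Start with a non-zero element of $\mathcal L_\nu$, and divide it by irreducible polynomials as in Lemma 2.1(b). The quotients stay in $\mathcal L_\nu$, because $\mathsf S$ is $G$-invariant and $\mathcal D$ is a domain. The degree of $b^-$ drops at each step. So we reach an element $\partial_\nu$ whose zero locus contains no hypersurface.

For any other non-zero $d\in\mathcal L_\nu$, Lemma 3.1 gives $dp=\partial_\nu q$ with $p,q$ coprime. Then $\partial_\nu$ vanishes on $\{p=0\}$, so $p$ is constant. This proves the first two assertions.

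The product $\partial_{\nu'}\partial_\nu$ lies in $\mathcal L_{\nu+\nu'}$. By Lemma 2.1(a) its zero locus contains no hypersurface, so it is a generator. Applying it to the vectors $f_\lambda$ gives the second identity in (3.4). ∎

**Corollary 3.4 (Linkage).** *The zero set of $b_\nu$ is a finite union of hyperplanes, and none of its points has antidominant real part. For each such hyperplane $\Pi$ there are $w\in W$ and $\beta$ satisfying (3.1) with*

$$w(y+\rho_L)=y+\rho_L-\beta\qquad\text{for all }y\in\Pi.\tag{3.5}$$

*Proof.* The polynomial $b_\nu$ divides (3.2) for every $z$. In particular it divides the product of the forms (3.3). By (3.1) we have $(\rho_L,\beta_j)\le0$, so $(y,\beta_j)$ is a positive real number wherever (3.3) vanishes. This proves the first sentence, and with it Theorem 1.2(i).

Suppose $b_\nu(y)=0$. Then $Z(\mathfrak g)$ is the union of the subspaces on which the individual factors of (3.2) vanish at $y$. Hence one factor vanishes for all $z$. By Harish-Chandra's theorem, (3.5) holds at $y$ for some pair $(w,\beta_j)$. There are finitely many pairs and $\Pi$ is irreducible, so one pair works on all of $\Pi$. ∎

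## 4. The $\Gamma$-gauge

### 4.1. Comparing the two coordinates

Put

$$Q(y)=\prod_{\alpha>0,\ \alpha\notin\Phi_L}\langle y+\rho_L,\check\alpha\rangle .$$

By Weyl's formula, $\dim V_\lambda$ is a constant multiple of $Q(\lambda+\rho_P)$. Applying the longest element of the Weyl group of $L$ shows that $Q(-y)=\pm Q(y)$.

**Proposition 4.1.** *We have $b^+(\partial_\nu)\doteq b_\nu(-y)$, and*

$$b_\nu(y)\,Q(y)\doteq b_\nu(\nu-y)\,Q(\nu-y).\tag{4.1}$$

*Proof.* Since $\omega_Y=\mathcal O(-2\rho_P)$, the variety $X$ has a $G$-invariant volume form of degree $2\rho_P$. Formal transposition with respect to this form is a $G$-equivariant anti-involution $d\mapsto d^t$ of $\mathcal D$. It fixes functions, preserves degrees, and sends $p(y)$ to $p(-y)$.

It therefore preserves $\mathcal L_\nu$, so $\partial_\nu^t=\partial_\nu q$ for some $q\in\mathsf S$. Transposing again shows that $q$ is a non-zero constant. Transposing the identity $b_\nu=\sum g_id_i$ for $d=\partial_\nu$ now gives the first assertion.

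For $\lambda-\nu\in\Lambda^+$, the trace of $\sum g_id_i$ on $V_\lambda$ equals the trace of $\sum d_ig_i$ on $V_{\lambda-\nu}$. So

$$b_\nu(y)\,Q(y)=b^+(\partial_\nu)(y-\nu)\,Q(y-\nu)$$

on a Zariski dense set. This is (4.1). ∎

### 4.2. Orders along parallel walls

Let $\gamma\colon\Lambda\to\mathbb Z$ be a surjective linear form that is non-negative on $\Lambda^+$. For $c\in\mathbb R$, let $o_\nu(c)$ and $q(c)$ be the orders of vanishing of $b_\nu$ and $Q$ along $\{\gamma=c\}$.

If $c\le0$, this hyperplane contains a real antidominant point, so $o_\nu(c)=0$. By (3.4),

$$o_{\nu+\nu'}(c)=o_\nu(c)+o_{\nu'}\bigl(c-\gamma(\nu)\bigr).$$

It follows that $o_\nu(c)$ takes the same value $o(c)$ for all $\nu$ with $\gamma(\nu)\ge c$. For general $\nu$ we then have

$$o_\nu(c)=o(c)-o\bigl(c-\gamma(\nu)\bigr).\tag{4.2}$$

**Lemma 4.2.** *If $c_1,c_2\ge0$ and $c_1-c_2\in\mathbb Z$, then $o(c_1)+q(c_1)=o(c_2)+q(c_2)$.*

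*Proof.* Suppose $c,c'\ge0$ and $c+c'=\gamma(\nu)$ with $\nu\in\Lambda^+$. The map $y\mapsto\nu-y$ exchanges the two hyperplanes, so (4.1) gives $o(c)+q(c)=o(c')+q(c')$. The monoid $\gamma(\Lambda^+)$ contains all large integers. Hence one large $c'$ works for both $c=c_1$ and $c=c_2$. ∎

### 4.3. Full flag varieties

*Proof of Theorem 1.2(ii).* Here $\rho_L=0$. In (3.5), the map $w-1$ has rank one. So $w=s_\alpha$ for a positive root $\alpha$, and $\beta=c\alpha$ with $c\in\mathbb Z_{>0}$. Thus $\Pi=\{\langle y,\check\alpha\rangle=c\}$.

Conversely, take $\gamma=\check\alpha$. Then $q(0)=1$, $o(0)=0$, and $q(c)=0$ for $c\neq0$. Lemma 4.2 gives $o(c)=1$ for all $c\in\mathbb Z_{>0}$. ∎

By (4.2) we obtain

$$b^+(\partial_\nu)\doteq\prod_{\alpha>0}\ \prod_{c=1}^{\langle\nu,\check\alpha\rangle}\bigl(\langle y,\check\alpha\rangle+c\bigr)=\frac{\Gamma_G(y+\nu)}{\Gamma_G(y)} .$$

This is the inverse of the gauge (1.1). The product formula in this case is known; see [Ka] and [BBP].

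### 4.4. Type A

*Proof of Theorem 1.2(iii).* The entries of $y+\rho_L$ in the $i$-th block form the segment

$$S_i=\Bigl\{y_i+\tfrac{n_i-1}2,\ y_i+\tfrac{n_i-3}2,\ \dots,\ y_i-\tfrac{n_i-1}2\Bigr\}.$$

*Step 1: the listed walls occur.* Take $\gamma=y_i-y_j$ with $i<j$, and put $c_0=|n_i-n_j|/2$. The order $q(c)$ is the cardinality of $S_i\cap S_j$ when $y_i-y_j=c$. It equals $\min(n_i,n_j)$ for $c=c_0$, and it is smaller for $c\in c_0+\mathbb Z_{>0}$. By Lemma 4.2, $o(c)>0$ for these $c$.

*Step 2: no other walls occur.* Let $\Pi,w,\beta$ be as in (3.5). Since $\beta\notin\operatorname{span}\Phi_L$, the permutation $w$ moves an entry between two different blocks $i<j$. Comparing that entry on both sides of (3.5) shows that $\Pi=\{y_i-y_j=c\}$ with $c\in c_0+\mathbb Z$. Corollary 3.4 gives $c>0$. No other difference of block coordinates is constant on $\Pi$, so $w$ preserves all other blocks.

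Since $-\beta$ is $L$-dominant, each block of $y+\rho_L-\beta$ has distinct entries. Suppose $c\le c_0$, so that one of $S_i,S_j$ contains the other. Every entry of the shorter segment then occurs twice, and must appear in both new blocks. So the new blocks equal the old ones as sets. This forces $\beta\in\operatorname{span}\Phi_L$, a contradiction. Hence $c>c_0$. ∎

## 5. Hartogs property for the lowering operators

By construction, $Z(\partial_\nu)$ has codimension at least two. Multiplicativity improves this.

**Theorem 5.1.** *$Z(\partial_\nu)=\emptyset$ for every $\nu\in\Lambda^+$.*

*Proof.* Suppose $y_0\in Z(\partial_\nu)$, and fix an ample $\mu$. Let $y\in y_0+\Lambda$. For large $N$, both

$$\nu_1=y-y_0+N\mu,\qquad \nu_2=2N\mu-\nu-\nu_1$$

lie in $\Lambda^+$. By (3.4),

$$\partial_\mu^{2N}\doteq\partial_{\nu_2}\,\partial_\nu\,\partial_{\nu_1}.$$

By Lemma 2.1(a), the right side vanishes at $y_0+\nu_1=y+N\mu$, while the zero locus of the left side lies in $Z(\partial_\mu)+\mathbb Z\mu$. So $Z(\partial_\mu)$ meets $y+\mathbb Z\mu$.

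This holds for every $y\in y_0+\Lambda$. Hence the image of $Z(\partial_\mu)$ in $\mathfrak a^*/\mathbb C\mu$ is Zariski dense. So $Z(\partial_\mu)$ contains a hypersurface, contradicting Proposition 3.3. ∎

Return to $R=R_\mu$ and $\mathcal B=D(R)$. For $k\ge0$ put

$$p_k^-(E)=b_{k\mu}(\rho_P+E\mu),\qquad p_k^+(E)=b_{k\mu}(-\rho_P-E\mu).$$

**Corollary 5.2.** *$(R_k\mathcal B_{-k})^G=p_k^-(E)\,\mathbb C[E]$ and $(\mathcal B_{-k}R_k)^G=p_k^+(E)\,\mathbb C[E]$.*

*Proof.* Let $\bar\partial\in\mathcal B_{-k}$ be the restriction of $\partial_{k\mu}$. By Theorem 5.1 it vanishes at no value of $E$.

Let $d\in\mathcal B_{-k}$ be a non-zero lowest weight vector of weight $-k\mu$. Lemma 3.1 gives $dp=\bar\partial q$ with coprime $p,q\in\mathbb C[E]$. A root of $p$ would be a zero of $\bar\partial$, so $d\in\bar\partial\,\mathbb C[E]$.

By complete reducibility, the two spaces of invariants are the images of $(R_k\otimes\mathcal B_{-k})^G$ under multiplication in the two orders. They therefore consist of the elements $b^-(d)$ and $b^+(d)$ respectively. Now apply Proposition 4.1. ∎

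## 6. The proof of the main theorem

### 6.1. The criterion

*Proof of Theorem 1.2.* Assertions (i)–(iii) were proved in §§3–4. By (3.4), every $b_\nu$ divides $b_{k\mu}$ for all large $k$. So $\rho_P+s\mu$ lies in $\Sigma\cap(-\Sigma)$ if and only if $p_k^+(s)=p_k^-(s)=0$ for some $k$.

*Step 1: no common zero implies simplicity.* Let $I\subset\mathcal B$ be a non-zero ideal. A non-zero element of $I$ of least order commutes with $R$, so $I\cap R\neq0$. This intersection is graded and $G$-stable, so it contains some $R_k$. By Corollary 5.2, $I$ contains $p_k^+(E)$ and $p_k^-(E)$. If these are coprime, then $I=\mathcal B$.

For the converse, fix $k$ and $s$ with $p_k^+(s)=p_k^-(s)=0$. The real part of $\rho_P+(s+j)\mu$ is dominant for $j\gg0$ and antidominant for $j\ll0$. So by (i) there is $N\ge1$ such that

$$p_K^+(s+j)\ne0,\qquad p_K^-(s-j)\neq0\qquad\text{for all }j\ge N\text{ and all }K.\tag{6.1}$$

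Put $\mathcal A=\mathcal B_0/(E-s)\mathcal B_0$. By Lemma 2.2, $\mathcal A^G=\mathbb C$. For $j\in\mathbb Z$, let $J_j\subset\mathcal A$ be the image of $\mathcal B_{-j}\mathcal B_j$. It is a $G$-stable two-sided ideal.

*Step 2: $J_j\ne\mathcal A$ for $|j|\ge N$.* If $d\in\mathcal B$ has order at most $e$, then commuting functions past $d$ gives

$$\mathfrak m^{K}d\subset\mathcal B\,\mathfrak m^{K-e},\qquad d\,\mathfrak m^{K}\subset\mathfrak m^{K-e}\,\mathcal B\qquad(K\ge e).\tag{6.2}$$

Let $j\ge N$, and suppose $\sum_l a_ld_l\equiv1$ in $\mathcal A$, with $a_l\in\mathcal B_{-j}$ and $d_l\in\mathcal B_j$. Take $K\ge k+\max_l\operatorname{ord}d_l$. Then

$$\sum_l a_l\,p_K^+(E)\,d_l\equiv p_K^+(s+j),$$

which is non-zero by (6.1). Since $p_K^+(E)\in\mathcal BR_K$, (6.2) shows that the left side lies in $\mathcal B\mathfrak m^k\cap\mathcal B_0=\mathcal B_{-k}R_k$. So

$$1\in\mathcal B_{-k}R_k+(E-s)\mathcal B_0 .$$

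Projecting to $G$-invariants and using Corollary 5.2, we get $1\in(p_k^+(E),\,E-s)$. This contradicts $p_k^+(s)=0$.

Now suppose $\sum_l d_la_l\equiv1$, with $d_l\in\mathcal B_j$ and $a_l\in\mathcal B_{-j}$. Then

$$\sum_l d_l\,p_K^-(E)\,a_l\equiv p_K^-(s-j)\neq0 .$$

For large $K$ the left side lies in $R_k\mathcal B_{-k}$. Projecting to invariants contradicts $p_k^-(s)=0$. So $J_{-j}\neq\mathcal A$ as well.

*Step 3: a proper ideal.* A $G$-stable ideal of $\mathcal A$ is proper exactly when it has no non-zero invariants. Taking invariants is exact, so

$$J=\sum_{|j|\ge N}J_j$$

is proper. Let $I\subset\mathcal B$ be the ideal generated by $R_{2N}$. Its part of degree zero is

$$\sum_{i\in\mathbb Z}\mathcal B_{-i-2N}\,R_{2N}\,\mathcal B_i .$$

The $i$-th term maps into both $J_i$ and $J_{i+2N}$, and at least one of $|i|$ and $|i+2N|$ is $\ge N$. So this part maps into $J$, and $1\notin I$. Thus $\mathcal B$ is not simple. ∎

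### 6.2. Examples

*Proof of Corollary 1.3.* (a) The line is $\mathbb C\rho_P$. By Theorem 1.2(i), its points $t\rho_P$ in $\Sigma$ have $\operatorname{Re}t>0$, and those in $-\Sigma$ have $\operatorname{Re}t<0$.

(b) The two differences of block coordinates of $\rho_P+s\mu$ are $n/2+sa$ and $m/2+sb$. By Theorem 1.2(iii), this point lies in $\Sigma$ if and only if

$$sa\in 1-k+\mathbb Z_{\ge0}\quad\text{or}\quad sb\in\mathbb Z_{\ge0}.$$

It lies in $-\Sigma$ if and only if

$$sa\in k-n-1-\mathbb Z_{\ge0}\quad\text{or}\quad sb\in-m-\mathbb Z_{\ge0}.$$

Membership in $-\Sigma$ forces $s<0$. Membership in $\Sigma$ then forces $sa=-i$ with $1\le i\le k-1$. Since $k-n-1<1-k$, the remaining condition is that $-sb=ib/a$ be an integer $\ge m$. ∎

*Proof of Theorem 1.1(a).* The $SL_2$-invariants of $\operatorname{Mat}_{2\times4}$ form the Plücker ring $\mathsf A$ of $\operatorname{Gr}(2,4)$. Taking $\mathbb G_m$-invariants gives

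$$\mathbb C[V]^H=\bigoplus_{k\ge0}\mathsf A_k\otimes\mathbb C[z_1,z_2]_{2k}.\tag{6.3}$$

This is $R_\mu$ for $\operatorname{Gr}(2,4)\times\mathbb P^1$ and $\mu=(1,2)$. Corollary 1.3(b) applies with $i=1$. ∎

**Remark 6.1.** Cones for simple groups can fail too. Take $SL_4/B$ with $\mu=\omega_1+\omega_2+4\omega_3$, and put $y=\rho-\mu/2$. Then $\langle y,\check\alpha_1+\check\alpha_2\rangle=1$ and $\langle y,\check\alpha_3\rangle=-1$, so $D(R_\mu)$ is not simple.

For full flag varieties, the wall in $\Sigma$ must come from a non-simple root. Indeed, if $\langle\rho+s\mu,\check\alpha_i\rangle\ge1$ for a simple root $\alpha_i$, then $s\ge0$, and the point is not in $-\Sigma$.

## 7. Arbitrary reductive groups

In Theorem 1.1(a), the non-abelian factor lets a module stop in the downward direction at a negative degree, and the factor $\mathbb C^2$ lets it stop in the upward direction at the same degree. We now reproduce this for any group.

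Let $H$ be as in Theorem 1.1(b). The map $H\to H/Z(H)\times H/[H,H]$ is surjective. So we may assume $H=S\times\mathbb G_m$, with $S$ simple and adjoint.

Let $F$ be the irreducible $S$-module whose highest weight is $2\rho$, the sum of the positive roots of $S$. It is faithful and self-dual. Put

$$V'=F^{\oplus n},\qquad V=V'\oplus\mathbb C^m,\qquad (g,t)(v,z)=(t^mgv,\ t^{-1}z),$$

where $m$ and $n-\dim F+1$ are both at least $\dim H+2$. Let $V'_\circ\subset V'$ be the set of tuples that span $F$. Put $R=\mathbb C[V]^H$.

### 7.1. Lifting operators

The next lemma is an easy case of Schwarz's lifting theory [Sc].

**Lemma 7.1.** *$D(R)=D(V)^H/(D(V)\mathfrak h)^H$.*

*Proof.* Put $V_\circ=V'_\circ\times(\mathbb C^m\setminus0)$. Its complement has codimension at least $\dim H+2$. It is the union of the non-vanishing loci of the invariants $\Delta\, z_j^{m\dim F}$, where $\Delta$ runs over the maximal minors on $V'$.

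The group $H$ acts freely on $V_\circ$. By Luna's slice theorem, $V_\circ\to V_\circ/H$ is a principal bundle over a smooth open subset of $\operatorname{Spec}R$. The ring of functions on that subset is $R$. Hence

$$D(R)=\Gamma(V_\circ,\mathscr D_V/\mathscr D_V\mathfrak h)^H .$$

Over $V_\circ$, the Chevalley–Eilenberg complex $\mathscr D_V\otimes\bigwedge^\bullet\mathfrak h$ resolves $\mathscr D_V/\mathscr D_V\mathfrak h$. It has length $\dim H$, and its terms are free $\mathcal O_V$-modules. The codimension bound gives $\mathcal O(V_\circ)=\mathbb C[V]$ and $H^i(V_\circ,\mathcal O)=0$ for $1\le i\le\dim H$. The hypercohomology spectral sequence therefore yields

$$\Gamma(V_\circ,\mathscr D_V/\mathscr D_V\mathfrak h)=D(V)/D(V)\mathfrak h .$$

Now take $H$-invariants. ∎

### 7.2. An invariant function of negative degree

Grade differential operators on a vector space so that coordinates have degree $1$ and derivatives have degree $-1$. Give $S$ and $F$ their split real forms.

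**Lemma 7.2.** *There is a positive smooth function $u$ on $V'_\circ(\mathbb R)$ that is $S(\mathbb R)$-invariant, homogeneous of degree $-1$, and killed by every element of $D(V')^S$ of negative degree.*

*Proof.* We use an integral of Penrose type. The closed orbit $\mathcal Y\subset\mathbb P(F^*)$ is the flag variety of $S$ in its anticanonical embedding. So even functions of degree $-1$ on the real punctured cone over $\mathcal Y$ are the same as densities on $\mathcal Y(\mathbb R)$, compatibly with the action of $S(\mathbb R)$.

For $\xi$ in that cone and $v=(v_1,\dots,v_n)\in V'_\circ(\mathbb R)$, put

$$\phi_\xi(v)=\Bigl(\sum_{i=1}^n\langle\xi,v_i\rangle^2\Bigr)^{-1/2},\qquad u(v)=\int_{\mathcal Y(\mathbb R)}\phi_\xi(v).$$

The sum is positive because the $v_i$ span $F$. Hence $u$ is smooth, positive, invariant, and of degree $-1$.

Let $d\in D(V')^S$ have degree $-k<0$. It suffices to show that $d\phi_\xi=0$ for each $\xi$. By invariance, we may take $\xi$ to be a highest weight vector of $F^*$.

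Use linear coordinates on $V'$ coming from a weight basis of $F^*$. Give a coordinate of weight $\eta$ the *depth* $\langle2\rho-\eta,2\check\rho\rangle$, and give the corresponding derivative the opposite depth. All coordinates have non-negative depth, and depth zero occurs only for the coordinates $\langle\xi,v_i\rangle$.

Since $d$ has weight zero, its depth is $-k\langle2\rho,2\check\rho\rangle<0$. Write $d$ with derivatives on the right. Each monomial then contains a derivative with respect to a coordinate of positive depth. The function $\phi_\xi$ does not depend on such coordinates, so $d\phi_\xi=0$. ∎

### 7.3. Proof of Theorem 1.1(b)

Let $\delta$ be the delta function at $0\in\mathbb C^m$, which has degree $-m$. Consider the element

$$\eta=u\otimes\delta$$

of the $D(V)$-module $C^\infty(V'_\circ(\mathbb R),\mathbb C)\otimes D(\mathbb C^m)\delta$.

The Lie algebra of $S$ kills $\eta$. The Lie algebra of $\mathbb G_m$ acts through $mE_{V'}-E_{\mathbb C^m}$, where $E_{V'}$ and $E_{\mathbb C^m}$ are the Euler operators. This acts on $\eta$ by $-m+m=0$. So $\mathfrak h\eta=0$, and by Lemma 7.1 the space $M=D(V)^H\eta$ is a non-zero $D(R)$-module.

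We have

$$D(V)^H=\bigoplus_{k\in\mathbb Z}D(V')^S_k\otimes D(\mathbb C^m)_{mk}.$$

The summands with $k>0$ kill $\eta$, because operators of positive degree kill $\delta$. Those with $k<0$ kill $\eta$ by Lemma 7.2. So $M$ is obtained from $\eta$ by the summand with $k=0$, and hence $R_{>0}M=0$.

The annihilator of $M$ is a proper two-sided ideal of $D(R)$. It contains $R_{>0}\neq0$, so $D(R)$ is not simple. ∎

## Appendix A. A direct check of the smallest example

This proof of Theorem 1.1(a) does not use §§2–5. Let $R$ be the ring (6.3). Let $p_{ij}\in\mathsf A$ be the Plücker coordinates, and put $q=p_{12}$, $u_1=qz_1^2$ and $u_2=qz_2^2$. Differential operators extend to localizations, so

$$\mathcal N=R_{u_1u_2}/(R_{u_1}+R_{u_2})$$

is a graded $D(R)$-module. Explicitly,

$$\mathcal N_k=\bigoplus_{a,b<0,\ a+b=2k}\mathsf A[q^{-1}]_k\;z_1^az_2^b .$$

In particular $\mathcal N_k=0$ for $k\ge0$, and the element $\eta=(qz_1z_2)^{-1}$ has a non-zero class in $\mathcal N_{-1}$.

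We show that every $d\in D(R)$ of negative degree kills $\eta$. It then follows that $D(R)\eta\subset\mathcal N_{-1}$. So $R_{>0}$ annihilates a non-zero module, and $D(R)$ is not simple.

*Step 1: a chart.* Invert $t=p_{34}z_1^2$. Then $R_t=\mathbb C[x,w,t^{\pm1}]$, where $x\in\operatorname{Mat}_{2\times2}$ and $w=z_2/z_1$. In these coordinates $\eta=\pm\,t^{-1}w^{-1}\det(x)^{-1}$. Put

$$\mathcal M=D(\operatorname{Mat}_{2\times2})\cdot{\det}^{-1}.$$

Let $d$ have degree $1-l$ with $l\ge2$, and write $d\eta=\sum g_{ab}z_1^az_2^b$ with $g_{ab}\in\mathsf A[q^{-1}]_{-l}$. Reading $d$ in the chart shows that each $g_{ab}$, after setting $p_{34}=1$, lies in $\mathcal M$.

*Step 2: reduction to a power of $q$.* The elements of $\mathsf A[q^{-1}]_{-l}$ with this property form an $\mathfrak{sl}_4$-submodule, because $\mathfrak{sl}_4$ acts in the chart by polynomial differential operators. The maximal nilpotent subalgebra for which $q$ is a highest weight vector acts locally nilpotently on $\mathsf A[q^{-1}]_{-l}$, with invariants $\mathbb Cq^{-l}$. So if $d\eta\neq0$, then $\det^{-l}\in\mathcal M$, and hence $\det^{-2}\in\mathcal M$.

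*Step 3: a period.* Integrate against the holomorphic volume form $dx$ over the cycle $U(2)\subset GL_2$. This kills derivatives. Modulo derivatives, every element of $\mathcal M$ has the form $g\det^{-1}$ with $g$ a polynomial. The homogeneous components of $g\det^{-1}dx$ have degree at least $2$, so they integrate to zero by invariance of $U(2)$ under scalar rotations.

On the other hand, $\det^{-2}dx$ is the invariant volume form of $GL_2$, and its integral over $U(2)$ is non-zero. So $\det^{-2}\notin\mathcal M$, and $d\eta=0$. ∎
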